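# Approximating Node-Connectivity Survivable Networks within a Polynomial of the Maximum Requirement

Claude

*Autonomous unpublished manuscript*

**Abstract**

We give a deterministic polynomial-time $k^{O(1)}$-approximation algorithm for the survivable network design problem with arbitrary node-connectivity requirements, where $k$ is the largest requirement. The guarantee does not depend on the number of nodes or terminals, and it holds relative to the standard LP relaxation. Thus the problem has a constant-factor approximation for every fixed $k$; this was previously known only for $k\le 2$. Together with known lower bounds, the result shows that the approximability and the integrality gap, as functions of $k$, are both $k^{\Theta(1)}$.

## 1 Introduction

In survivable network design, one looks for a cheapest subgraph in which each pair of nodes is joined by a prescribed number of disjoint paths. For edge-disjoint paths, Jain [12] gave a 2-approximation that handles all requirements. No comparably general constant-factor result has been available for node-disjoint paths, even when no pair asks for more than three paths.

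All graphs in this paper are undirected. An instance of *node-connectivity SNDP* consists of a graph $G$ on $n$ nodes, nonnegative edge costs $c$, and a requirement $r(s,t)\in\{0,1,\dots,k\}$ for each pair of nodes. A subgraph is feasible if it contains $r(s,t)$ internally disjoint $s$–$t$ paths for all $s,t$. We assume that $G$ is feasible, and write $\mathrm{opt}(G)$ for the minimum cost of a feasible subgraph.

### 1.1 Previous results

A 2-approximation is known for $k=1$ [1, 11] and for $k=2$ [8]. For larger $k$, Chuzhoy and Khanna [6] obtained the guarantee $O(k^3\log n)$, in which $n$ may be replaced by the number of terminals. This has remained the best general bound; see [15] for a recent account. Chakraborty, Chuzhoy and Khanna [3] proved that the problem is $k^{\Omega(1)}$-hard to approximate, and that the standard LP has integrality gap $\tilde\Omega(k^{1/3})$.

Guarantees independent of $n$ are known in special cases. For uniform requirements, Cheriyan and Végh [4] gave a 6-approximation when $n\ge k^3(k-1)+k$. Nutov [18] obtained $4+\varepsilon$ for larger $n$, and Belgi and Nutov [2] recently obtained a constant for all $n$ and $k$. Guarantees depending only on $k$ are also known for rooted requirements [16], for uniform requirements on a subset of the nodes [14], for metric costs [5], and for augmentation when every new edge has unit cost [17].

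For arbitrary pairs and costs, the dependence on $n$ has persisted. Even for adding one path between selected pairs of a $k$-connected graph, the recent guarantee of Long, Mahabadi and Tarnawski [15] is $O(k+\log n)$.

This leaves a basic question: does node-connectivity SNDP admit an approximation guarantee that is a function of $k$ alone?

### 1.2 Our result and the main ideas

We show that it does, and that the function can be a polynomial.

**Theorem 1.1.** *There is a deterministic polynomial-time algorithm for node-connectivity SNDP that finds a feasible subgraph of cost $O(k^{25})\cdot\mathrm{opt}(G)$. The same bound holds with $\mathrm{opt}(G)$ replaced by the optimum of the standard set-pair LP relaxation.*

The running time is polynomial when $k$ is part of the input. We have not optimized the exponent, and the bound of [6] remains better when $k$ is large compared with $(\log n)^{1/22}$.

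As in [20], we raise the connectivity by one at a time, and each stage covers a family of minimum node cuts by new edges, called *links*. In edge-connectivity problems these cuts can be uncrossed, and a primal-dual algorithm applies. Here they cannot. The method of [6] covers the family by randomly chosen subfamilies that can be uncrossed, and the factor $\log n$ comes from the union bound that puts every cut in some subfamily. We work with the whole family instead, and bound how often uncrossing can fail at any one link.

### 1.3 Compatible cuts

Like [4], we begin by isolating the obstruction to uncrossing. Label each cut by a demand pair that it separates. Two labelled cuts can be uncrossed unless a terminal of one lies in the separator of the other. If this does not happen, we call them *compatible*.

A separator has fewer than $k$ nodes and a label has two. It follows that every sequence of labelled cuts in which each is incompatible with its predecessors has length $k^{O(1)}$. A skew version of this statement, Lemma 2.3, is the source of all the polynomial factors in our analysis.

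### 1.4 Overview of the algorithm

We maintain a set of *centres* that meets both sides of every uncovered cut. From each centre we grow dual variables on increasing sequences of cuts, subject to a budget. If most centres finish within the budget, we discard a fraction of the centres. Otherwise we double the budget.

The danger is that the dual variables charge the same link at many budget scales. To prevent this, we store a few cuts from each sequence as *clusters*. A later sequence passes through a compatible cluster without raising any dual variable. Repeated charges to a link therefore produce a sequence of incompatibilities, and so are few. The links used in passing through a cluster must still be paid for. We always prefer the newest cluster, and then repeated uses of an old cluster also produce a sequence of incompatibilities.

The result for one stage is as follows. The terms are defined in Section 2.

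**Theorem 1.2.** *Suppose that every demand pair is joined by at least $\ell$ internally disjoint paths in $H$. One can find in polynomial time a set of links that covers all tight cuts and costs $O((\ell+1)^{24})\,\tau$, where $\tau$ is the optimum of* (LP).

Section 2 sets up the notation, outlines the algorithm, and states the two estimates that prove Theorem 1.2. Section 3 describes the work done at one centre. Section 4 proves the two estimates, and Section 5 treats the running time. Section 6 lists open questions. The standard derivation of Theorem 1.1 from Theorem 1.2 is in the Appendix.

## 2 Cuts, LP relaxation, and compatibility

In the *augmentation problem* we are given a graph $H$ on a node set $V$, an integer $\ell\ge0$, a set $L$ of links with nonnegative costs $c$, and a set of *demands*. A demand is an ordered pair of distinct nonadjacent nodes that are joined by at least $\ell$ internally disjoint paths in $H$. The reverse of a demand is also a demand.

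We encode the set-pairs of Frank and Jordán [9] as ordinary sets. Give each node $v$ two *copies* $v^-$ and $v^+$. A *cut* is a set $X$ of copies such that $v^+\in X$ implies $v^-\in X$, and also $u^-\in X$ for every neighbour $u$ of $v$ in $H$. Put
$$\operatorname{int}X=\{v: v^+\in X\},\qquad \operatorname{ext}X=\{v:v^-\notin X\},\qquad \partial X=V-\operatorname{int}X-\operatorname{ext}X .$$
No edge of $H$ joins $\operatorname{int}X$ to $\operatorname{ext}X$. The *reverse* $X^*$ is the cut with these two sets exchanged. Cuts are closed under intersection and union, and $(X\cap Y)^*=X^*\cup Y^*$. The *order* $|\partial X|$ is the number of minus copies in $X$ less the number of plus copies, so it is a modular function.

A cut $X$ *separates* $(s,t)$ if $s\in\operatorname{int}X$ and $t\in\operatorname{ext}X$. A cut that separates a demand has order at least $\ell$, and it is *tight* if its order is $\ell$.

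A link $uv$ has two *arcs*, $u^+\to v^-$ and $v^+\to u^-$. It *covers* $X$ if one of its arcs leaves $X$; in that case it also covers $X^*$. Let $\delta(X)$ be the set of links covering $X$. The task is to cover all tight cuts, and we assume that this is possible. The relaxation is
$$\tau=\min\Big\{\sum_{e\in L}c_ex_e:\ x(\delta(X))\ge1\text{ for all tight }X,\ \ x\ge0\Big\}.\tag{LP}$$

For $F\subseteq L$, a cut is *$F$-open* if it is tight and no link of $F$ covers it. We say *open* when $F$ is the set of links bought so far. An arc that leaves $X\cap Y$ or $X\cup Y$ leaves $X$ or $Y$. Together with modularity, this gives the following.

**Fact 2.1.** *If $X,Y$ are $F$-open and each of $X\cap Y$, $X\cup Y$ separates a demand, then both are $F$-open.*

**Lemma 2.2.** *Let $X$ and $W$ be $F$-open cuts separating the demands $(s,t)$ and $(s',t')$, respectively. Suppose $s,t\notin\partial W$ and $s',t'\notin\partial X$. Then at least one of the following holds.*

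(a) *$s\in\operatorname{int}W$ and $t'\in\operatorname{ext}X$. In this case $X\cap W$ separates $(s,t)$, $X\cup W$ separates $(s',t')$, and both are $F$-open.*

(b) *$s'\in\operatorname{int}X$ and $t\in\operatorname{ext}W$. In this case $X\cap W$ separates $(s',t')$, $X\cup W$ separates $(s,t)$, and both are $F$-open.*

(c) *$X\cap W^*$ is $F$-open.*

*Proof.* The conclusions in (a) and (b) follow from Fact 2.1. If (a) fails, then $X\cap W^*$ separates $(s,t)$ or $(t',s')$. If (b) fails, then $W\cap X^*$ separates a demand, and hence so does its reverse $X\cup W^*$. If both fail, apply Fact 2.1 to $X$ and $W^*$. □

A *tag* is a triple $\alpha=(d,X,A)$, where $d$ is a demand and $X,A$ are tight cuts separating $d$. Its *terminals* are the two nodes of $d$, and its *boundary* is $\partial\alpha=\partial X\cup\partial A$. Two tags are *compatible* if neither has a terminal in the boundary of the other. Every tag is compatible with itself. Throughout, let
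$$\nu=8(\ell+1)^2,\qquad \mu=(2\ell+1)^4 .$$

The next lemma uses two known arguments for set-pair inequalities: sampling, as in [19, 6], and rank, as in [10].

**Lemma 2.3.** (i) *A family of pairwise incompatible tags has at most $\nu$ members.*

(ii) *Let $\beta_1,\dots,\beta_h$ and $\alpha_1,\dots,\alpha_h$ be tags. Suppose that $\beta_i$ is compatible with $\alpha_i$ for all $i$, and incompatible with $\alpha_j$ for all $i<j$. Then $h\le\mu$.*

*Proof.* (i) Sample each node independently with probability $1/(\ell+1)$. For a given tag, the probability that both terminals are sampled and no boundary node is sampled is at least $e^{-2}(\ell+1)^{-2}\ge1/\nu$. These events are disjoint for incompatible tags.

(ii) Identify the nodes with distinct real numbers, and let $f_\alpha(x)=\prod_{v\in\partial\alpha}(x-v)$. This polynomial has degree at most $2\ell$. Let $s_i,t_i$ be the terminals of $\beta_i$, and let $s'_j,t'_j$ be those of $\alpha_j$. The matrix
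$$M_{ij}=f_{\beta_i}(s'_j)\,f_{\beta_i}(t'_j)\,f_{\alpha_j}(s_i)\,f_{\alpha_j}(t_i)$$
is triangular with nonzero diagonal. It is also the entrywise product of four matrices of rank at most $2\ell+1$. Hence $h=\operatorname{rank}M\le\mu$. □

The algorithm maintains a set $Z\subseteq V$ of *centres* that meets the interior of every open cut. The *halo* of $z\in Z$ is the family of open cuts $X$ with $Z\cap\operatorname{int}X=\{z\}$; similar families appear in [13, 7]. We use two consequences of the definition repeatedly.

- An open cut contained in a member of a halo belongs to that halo.
- If $X$ is in the halo of $z$ and $z\in\operatorname{int}W$, then case (c) of Lemma 2.2 cannot occur, since the interior of $X\cap W^*$ contains no centre.

Section 3 defines a *round* at a centre $z$ with budget $T$. A round buys some links, and it may report that $z$ *stalls*. The algorithm is shown in Figure 1, where $\varepsilon=1/(2\nu+2)$.

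> 1. Buy all links of cost zero, and stop if no open cut remains. Set $Z=V$ and $T=c_{\min}/|V|$, where $c_{\min}$ is the least positive link cost.
> 2. While an open cut exists, perform a *phase*:
>    - For each $z\in Z$ in turn, perform rounds at $z$ until its halo is empty or it stalls.
>    - If at least half of the centres stalled, double $T$. Otherwise, remove at least $\varepsilon|Z|$ centres using Lemma 2.4.
>
> Figure 1: The augmentation algorithm

**Lemma 2.4.** *If at least half of the centres have empty halos, then at least $\varepsilon|Z|$ centres can be removed so that the rest still meet the interior of every open cut.*

*Proof.* Give each inclusionwise minimal open cut $X$ a tag $(d,X,X)$. If two such cuts $X,W$ have compatible tags, then Lemma 2.2 and minimality give $X=W$ or $X\subseteq W^*$. By Lemma 2.3(i), each node is therefore interior to at most $\nu$ minimal open cuts.

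Let $Z'$ be the set of centres with empty halos. If all centres in the interior of a minimal open cut belong to $Z'$, then there are at least two of them; join two by an auxiliary edge. The resulting graph on $Z'$ has maximum degree at most $\nu$. Remove a maximal independent set of this graph from $Z$. Its size is at least $|Z'|/(\nu+1)$, and every minimal open cut retains a centre. □

Let $N_\varphi$ and $T_\varphi$ be the values of $|Z|$ and $T$ during the rounds of phase $\varphi$. The following two theorems are proved in Section 4. Since $\nu^8\mu^2=O((\ell+1)^{24})$, they give the guarantee in Theorem 1.2.

**Theorem 2.5.** $\sum_\varphi N_\varphi T_\varphi=O(\nu^2\mu)\,\tau$.

**Theorem 2.6.** *The links bought by the algorithm cost $O(\nu^6\mu)\sum_\varphi N_\varphi T_\varphi$.*

## 3 Covering a halo

This section describes one round at a centre $z$. Let $F$ be the set of links bought before the round. Nothing is bought until the end of the round.

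### 3.1 Chains of demands

For a demand $d$, let $\mathcal H_d$ be the family of cuts in the halo of $z$ that separate $d$. Call $d$ a *halo demand* if $\mathcal H_d\neq\emptyset$. By Fact 2.1, the family $\mathcal H_d$ then has a least member $A_d$ and a greatest member $B_d$, and it consists of all open cuts between them. Moreover, $A_d$ is contained in every open cut that separates $d$. The *size* of $d$ is $|A_d|$.

A *chain* is a sequence $d_1,\dots,d_q$ of halo demands with $A_{d_1}\subseteq\dots\subseteq A_{d_q}$ and $B_{d_1}\subseteq\dots\subseteq B_{d_q}$.

**Lemma 3.1.** (i) *There is a set of at most $\nu$ chains such that, for every halo demand $d$, some member $d'$ of one of the chains satisfies $\mathcal H_d\subseteq\mathcal H_{d'}$. In particular, the size of $d'$ is at most that of $d$.*

(ii) *For every chain, the family $\mathcal R=\mathcal H_{d_1}\cup\dots\cup\mathcal H_{d_q}$ is closed under intersection and union.*

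*Proof.* (i) Keep one demand for each inclusionwise maximal family $\mathcal H_d$. Order the kept demands by simultaneous inclusion of the $A$'s and the $B$'s.

Suppose that two of them have compatible tags $(d,B_d,A_d)$ and $(d',B_{d'},A_{d'})$. By Lemma 2.2, the cuts $A_d,A_{d'}$ are nested, and so are $B_d,B_{d'}$. If the two inclusions have opposite directions, then one of $\mathcal H_d,\mathcal H_{d'}$ contains the other, which is impossible. So $d$ and $d'$ are comparable. By Lemma 2.3(i), antichains have size at most $\nu$, and Dilworth's theorem applies.

(ii) Let $X\in\mathcal H_{d_a}$ and $Y\in\mathcal H_{d_b}$ with $a\le b$. Then $X\cap Y$ separates $d_a$ and $X\cup Y$ separates $d_b$. Apply Fact 2.1. □

### 3.2 Clusters and sweeps

At the end of each round, some tags are stored permanently as *clusters*. Let $\sigma=(d,C,A)$ be a cluster, with $d=(s,t)$. We call $C$ its *cut* and $s$ its *root*, and write $F_\sigma$ for the set of links bought before the round that stored it. For every copy $w\in C$, the cluster has a set of arcs $P_\sigma(w)$, called a *leg*. We also regard a leg as a set of links.

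An $F_\sigma$-open cut $W$ is *regular* for $\sigma$ if $s\in\operatorname{int}W$ and $W\cap C$ has order $\ell$. By modularity, the following condition suffices:
$$s\in\operatorname{int}W,\ \text{ and $W$ separates a demand whose second node lies in }\operatorname{ext}C.\tag{1}$$

**Proposition 3.2.** *Every cluster $\sigma=((s,t),C,A)$ has the following properties.*

(P1) *For $w\in C$, all arcs of $P_\sigma(w)$ have their heads in $C$. If $W$ is regular for $\sigma$ and $w\notin W$, then an arc of $P_\sigma(w)$ leaves $W$.*

(P2) *For $v\in\operatorname{int}C$, the graph $H+F_\sigma+P_\sigma(v^+)$ has an $s$–$v$ path with all nodes in $\operatorname{int}C$.*

*Now let $W$ be a cut that is open at the start of some later round.*

(P3) *If $W$ is regular for $\sigma$, then $v^-\in W$ for all $v\in\partial C$, and $\partial W\cap\operatorname{int}C=\emptyset$.*

(P4) *If some tag $(d',W,A')$ is compatible with $\sigma$, then $W$ or $W^*$ is regular for $\sigma$.*

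The proof is by induction on the rounds. We assume these properties for the clusters stored so far, and verify them for the new clusters in Section 3.4.

Fix a chain $d_1,\dots,d_q$ with family $\mathcal R$, and abbreviate $A_{d_a},B_{d_a}$ to $A_a,B_a$. For $U\subseteq B_q$, let $\operatorname{cl}(U)$ be the least member of $\mathcal R$ containing $U$. The *index* of $X\in\mathcal R$ is the least $a$ with $X\subseteq B_a$. Since $X\in\mathcal H_{d_b}$ for some $b\ge a$, we have $A_a\subseteq X$, and so $X\in\mathcal H_{d_a}$.

The *sweep* of the chain constructs members $X_0=A_1\subsetneq X_1\subsetneq\cdots$ of $\mathcal R$, called *states*. We identify a state $X$ of index $a$ with the tag $(d_a,X,A_a)$. Each state $X_i$ has a *duration* $y_i$, initially zero. The *load* of a link is the total duration of the states of this sweep that it covers.

To *cross* a link whose arc $u^+\to v^-$ leaves $X_i$ means to set $X_{i+1}=\operatorname{cl}(X_i\cup\{v^-\})$. If $v^-\notin B_q$, the sweep ends instead.

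A cut $X$ *splits* a cluster with cut $C$ if $C\not\subseteq X$ and $C\not\subseteq X^*$. A cluster is *eligible* at a state if it was stored in an earlier round, is compatible with the state, and is split by it. At a state $X_i$ of index $a$, the sweep takes the following step.

**Case 1: some cluster is eligible.** If an eligible cluster has been selected before in this sweep, select such a cluster. Otherwise select the most recently stored eligible cluster. Let the selected cluster be $\sigma$, with root $s$ and cut $C$.

When $\sigma$ is selected for the first time in this sweep, fix two *special copies*: a copy $w_0\in C-X_i^*$, and a copy $w_1\in C$ that lies in as few of $B_1,\dots,B_q$ as possible.

- If $s\in\operatorname{int}X_i$ and $C\subseteq B_a$, then *absorb* $\sigma$: set $X_{i+1}=\operatorname{cl}(X_i\cup C)$.
- Otherwise cross a link of $P_\sigma(w_0)\cup P_\sigma(w_1)$ that covers $X_i$.

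**Case 2: no cluster is eligible.** Increase $y_i$ until the total duration of the sweep is $T$, or some link covering $X_i$ has load equal to its cost. In the first event the sweep *times out* and ends. Otherwise it crosses that link, and we call this crossing *paid*.

The link required in Case 1 exists, by (P4) and (P1). If $s\in\operatorname{ext}X_i$, then $X_i^*$ is regular, and it misses $w_0$ because the reverses of the states decrease. If $s\in\operatorname{int}X_i$ and $C\not\subseteq B_a$, then $X_i$ is regular and $w_1\notin B_a\supseteq X_i$.

Note that loads never exceed costs, and that no cluster is eligible at a state of positive duration.

### 3.3 Legs and routes

For every copy $w$ that belongs to a state, we define a *leg* $P(w)$ and a *route* $R(w)$. Legs serve future clusters, and routes cover the present halo. Both are empty if $w\in X_0$. Otherwise let $w\in X_{i+1}-X_i$.

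If the step from $X_i$ crosses a link with arc $u^+\to v^-$, add this arc to $P(u^+)$ to obtain $P(w)$, and add the link to $R(u^+)$ to obtain $R(w)$.

Suppose instead that the step absorbs $\sigma$, with root $s$ and cut $C$. Since $\mathcal R$ is closed under union, we can fix $w'\in C-X_i$ with $w\in\operatorname{cl}(\{w'\})$. The state $X_i$ is regular for $\sigma$ by (1). By (P3), $w'$ is therefore a copy of a node $v\in\operatorname{int}C\cap\operatorname{ext}X_i$. Let $p$ be the last node of $\operatorname{int}X_i$ on the $s$–$v$ path given by (P2). Define
$$P(w)=P(s^+)\cup P_\sigma(w'),\qquad R(w)=R(p^+)\cup P_\sigma(v^+).$$

**Lemma 3.3.** *Let $X_j$ be a state of index $b$, and let $w\in X_j$.*

(i) *All arcs of $P(w)$ have their heads in $X_j$. Every $Y\in\mathcal H_{d_b}$ with $w\notin Y$ is left by an arc of $P(w)$.*

(ii) *Every $Y\in\mathcal R$ with $w\notin Y$ is covered by $R(w)$.*

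*Proof.* The statement about heads follows from the definition and (P1). We prove the rest by induction on the step at which $w$ enters. Every member of $\mathcal R$ contains $X_0$, so let $w\in X_{i+1}-X_i$.

Suppose the step crosses a link with arc $u^+\to v^-$. If $u^+\notin Y$, induction applies. Otherwise the arc leaves $Y$, because $v^-\in Y$ would give $w\in X_{i+1}\subseteq X_i\cup Y$.

Now suppose the step absorbs $\sigma$, and let $a\le b$ be the index of $X_i$. Then $C\subseteq B_a$. Also $w'\notin Y$, since $w\notin Y$.

For (i), we may assume $s^+\in Y$ by induction. As $C\subseteq B_b$, the cut $Y$ is regular for $\sigma$ by (1). By (P1), an arc of $P_\sigma(w')$ leaves $Y$.

For (ii), we may assume $p^+\in Y$ by induction. The cut $Y'=Y\cup X_i\in\mathcal R$ has index at least $a$, so it is regular for $\sigma$ by (1). By (P3), the path from $p$ to $v$ avoids $\partial Y'$. It starts in $\operatorname{int}Y'$, and it ends in $\operatorname{ext}Y'$ because $w'\notin Y'$. So one of its edges goes from $\operatorname{int}Y'$ to $\operatorname{ext}Y'\subseteq\operatorname{ext}Y$. The first end of this edge is $p$ or lies outside $\operatorname{int}X_i$, and in both cases it lies in $\operatorname{int}Y$. Since $Y$ is open, the edge is not in $H+F_\sigma$. It is therefore a link of $P_\sigma(v^+)$ that covers $Y$. □

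The sweep *passes* $d_a$ if it crosses a link by an arc $u^+\to v^-$ with $v^-\notin B_a$. Until this happens, all states are contained in $B_a$. In particular, a sweep that does not pass $d_a$ times out at a state of index at most $a$.

If the sweep passes $d_a$, take the first such crossing, and let the *route of $d_a$* be $R(u^+)$ together with the crossed link. By Lemma 3.3(ii), this route covers $\mathcal H_{d_1}\cup\dots\cup\mathcal H_{d_a}$.

### 3.4 Completing the round

A round begins by sweeping each of the chains of Lemma 3.1, independently.

An integer $m\ge0$ is *reached* if each sweep passes all demands of size at most $m$ in its chain. In this case, take from each chain the route of its last demand of size at most $m$, if there is one, and let $J_m$ be the union of these routes. By Lemma 3.1(i),
$$J_m\text{ covers }\mathcal H_d\text{ for every halo demand $d$ of size at most }m.\tag{2}$$
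Call $m$ *good* if it is reached and $J_m$ covers every open cut, in the halo or not, that separates a halo demand of size at most $m$. The value $0$ is good.

Let $m$ be the least value in $\{1,\dots,2|V|\}$ that is not good, or $m=2|V|$ if all are good. The round ends as follows.

1. Buy $J_{m-1}$. If $m$ is reached, buy $J_m$ as well. Otherwise report that $z$ *stalls*.
2. In each sweep, *retain* the states whose demands have size at most $m$, together with the steps taken from them. These states form an initial segment. Discard the rest.
3. In each sweep, scan the retained states from last to first, and choose a state if it is incompatible with all states chosen so far in that sweep.
4. Store every chosen state as a cluster, with the legs defined by its sweep. If its cut is $C$, buy the legs $P(v^-)$ for all $v\in\partial C$.

By Lemma 2.3(i), a sweep stores at most $\nu$ clusters. Its last retained state is one of them. Every retained state is compatible with some chosen state at or after it in the same sweep; fix one and call it the *guard* of that state. The routes bought in Step 1 involve only retained steps. If $z$ stalls, then some sweep has timed out and all its states are retained.

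*Proof of Proposition 3.2.* Let $\sigma=(d,C,A)$ be a new cluster, with $d=(s,t)$. Thus $F_\sigma=F$, $C\in\mathcal H_d$, $A=A_d$ and $|A|\le m$.

(P1) If $W$ is regular, then $W\cap C\in\mathcal H_d$. By Lemma 3.3(i), an arc of $P(w)$ leaves $W\cap C$. Its head is in $C$, so it leaves $W$.

(P2) Let $K$ be the component containing $v$ of the subgraph of $H+F+P(v^+)$ induced by $\operatorname{int}C$. Suppose $s\notin K$. Deleting from $C$ both copies of every node of $K$ gives an $F$-open cut $Y$ that separates $d$, has boundary $\partial C$, and misses $v^+$. By (P1), an arc of $P(v^+)$ leaves $Y$ and has its head in $C$. Its link joins $\operatorname{int}C-K$ to $K$, a contradiction.

(P3) The legs $P(v^-)$ for $v\in\partial C$ have been bought, and $W$ is still open. By (P1), all these copies $v^-$ lie in $W$. Hence $\partial C\subseteq\partial(W\cap C)$. Both sets have size $\ell$, so they are equal. A node of $\partial W\cap\operatorname{int}C$ would belong to the second set but not to the first.

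(P4) Let $d'=(s',t')$. Since $s\notin\partial W$, we may assume $s\in\operatorname{int}W$, reversing $W$ and $d'$ if necessary. If $t\in\operatorname{ext}W$ or $t'\in\operatorname{ext}C$, then $W\cup C$ separates a demand, and $W$ is regular by Fact 2.1.

Otherwise compatibility gives $t\in\operatorname{int}W$ and $t'\in\operatorname{int}C$. This is case (b) of Lemma 2.2 for the cuts $C$ and $W^*$, with demands $d$ and $(t',s')$. So $C\cap W^*$ is $F$-open, and therefore $z\in\operatorname{int}W^*$.

Now apply Lemma 2.2 to $A$ and $W^*$. Case (c) is excluded because $z\in\operatorname{int}W^*$, and case (a) because $s\in\operatorname{int}W$. Thus $A\cap W^*$ is a halo cut separating $(t',s')$. It misses $s^+$, so $(t',s')$ has size at most $|A|-1\le m-1$. Since $m-1$ is good, $J_{m-1}$ covers $W^*$. This contradicts the assumption that $W$ is open after the round. □

**Lemma 3.7.** *In each phase, at most $\nu+1$ rounds are performed at each centre.*

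*Proof.* Consider a round at $z$ that is not the last one in the phase. Its value $m$ is reached but not good. So there are a halo demand $d=(s,t)$ of size at most $m$ and an $(F\cup J_m)$-open cut $Y$ separating $d$. Associate the tag $(d,Y,A_d)$ with the round. By Lemma 2.3(i), it suffices to show that these tags are pairwise incompatible.

Suppose that the tag $(d',Y',X)$ of a later round at $z$ in this phase is compatible with $(d,Y,A_d)$. All other notation refers to the earlier round. The cut $X$ belongs to $\mathcal H_{d'}$ and is not covered by $J_m$. By (2), $d'$ has size greater than $m$.

Apply Lemma 2.2 to $X$ and $A_d$. Case (c) is impossible. In case (a), the cut $X\cap A_d$ would show that $d'$ has size at most $m$. Hence (b) holds, and $s\in\operatorname{int}X$.

Next apply the lemma to $X$ and $Y$, with $F\cup J_m$ in place of $F$. Case (c) is impossible since $z\in\operatorname{int}A_d\subseteq\operatorname{int}Y$. So $X\cap Y$ is $(F\cup J_m)$-open. It separates $d$ and is contained in $X$, so it belongs to $\mathcal H_d$. This contradicts (2). □

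## 4 Bounding the cost

From now on, a sweep consists only of its retained states and steps.

### 4.1 A lower bound on the LP optimum

*Proof of Theorem 2.5.* Call a phase *doubling* if it ends by doubling $T$. We construct a nearly feasible dual solution from these phases.

For each centre that stalls in a doubling phase $\varphi$, take one sweep of its last round with total duration $T_\varphi$. Call these sweeps *counted*. They all belong to different rounds.

The clusters stored by a counted sweep divide its states into at most $\nu$ consecutive blocks, each ending with a cluster. Choose a block of duration at least $2\theta_\varphi$, where $\theta_\varphi=T_\varphi/(2\nu)$. Keep the first $\theta_\varphi$ units of duration in this block as dual values on the corresponding cuts, and call the states that receive a positive value *counted*. Let $\bar y$ be the sum of these dual vectors over all counted sweeps.

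**Claim 4.1.** *For every link $e=uv$, we have $\sum_{X:\,e\in\delta(X)}\bar y_X\le5\mu c_e$.*

*Proof.* First consider all phases with $\theta_\varphi>c_e$ together. List, in time order, the counted sweeps of these phases in which $e$ covers a counted state. Let $\alpha_i$ be such a state in the $i$-th sweep, and let $\beta_i$ be its guard.

The states from $\alpha_i$ to the end of its block have total duration greater than $c_e$. Since loads do not exceed costs, $e$ does not cover all of them. Hence the last state of the block contains both $u^-$ and $v^-$, and so does the cut of $\beta_i$. It follows that every cut covered by $e$ splits $\beta_i$.

For $j>i$, the state $\alpha_j$ has positive duration, so $\beta_i$ is not eligible at $\alpha_j$. The two are therefore incompatible. By Lemma 2.3(ii), the list has at most $\mu$ sweeps. Each contributes at most $c_e$.

Now fix one doubling phase with $\theta_\varphi\le c_e$. List, in time order, its counted sweeps that have a counted state with $u$ in its interior. Let $\alpha_i$ be such a state in the $i$-th sweep, let $\beta_i$ be its guard, and let $z_i$ be the centre of the sweep. The cut of $\beta_i$ contains $u^-$ and $z_i^+$. If $j>i$ and $X$ is the cut of $\alpha_j$, then $u^-\notin X^*$ and $z_i^+\notin X$. So $\alpha_j$ splits $\beta_i$, and as before the list has at most $\mu$ sweeps.

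The same holds for $v$, so the phase contributes at most $2\mu\theta_\varphi$. The values $\theta_\varphi$ double from one doubling phase to the next. Hence the phases with $\theta_\varphi\le c_e$ contribute at most $4\mu c_e$ in total. □

By the claim and weak duality, the total value of $\bar y$ is at most $5\mu\tau$. A doubling phase contributes at least $N_\varphi\theta_\varphi/2$ to this total. Thus
$$\sum_{\varphi\text{ doubling}}N_\varphi T_\varphi\le20\nu\mu\tau .$$

Group the phases by their value of $T$. Within a group, $N_\varphi$ shrinks by a factor of at most $1-\varepsilon$ from each phase to the next. So the sum of $N_\varphi T_\varphi$ over a group is at most $1/\varepsilon$ times its first term. For the first group, this term is $c_{\min}\le\tau$, since some tight cut is covered by no link of cost zero. For any other group, it is twice the term of the preceding doubling phase. Altogether,
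$$\sum_\varphi N_\varphi T_\varphi\le\varepsilon^{-1}(1+40\nu\mu)\,\tau=O(\nu^2\mu)\,\tau.\qquad\square$$

### 4.2 Counting the uses of clusters

A *use* is a pair $(S,\sigma)$, where the sweep $S$ selects the cluster $\sigma$ in Case 1. The *guard of the use* is the guard of the first state at which $S$ selects $\sigma$. The use is *complete* if the cut of its guard contains the cut of $\sigma$, and *incomplete* otherwise.

**Lemma 4.2.** (i) *Every cluster has at most $\nu\mu$ complete uses.*

(ii) *Every cluster is the guard of at most $\mu$ incomplete uses.*

*Proof.* (i) A round has at most $\nu$ sweeps. It therefore suffices to bound by $\mu$ the length of a list of complete uses of $\sigma$ from different rounds, taken in time order. Let $\alpha_i$ be the state at which the $i$-th use first selects $\sigma$, and let $\beta_i$ be its guard.

Let $i<j$. The state $\alpha_j$ splits $\sigma$, so it also splits $\beta_i$, whose cut contains that of $\sigma$. The cluster $\beta_i$ was stored after $\sigma$ and before the round of $\alpha_j$. Since $\sigma$ is selected at $\alpha_j$ for the first time in that sweep, it is the most recent eligible cluster. Hence $\beta_i$ is incompatible with $\alpha_j$. Apply Lemma 2.3(ii).

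(ii) All uses with a given guard $\beta$ belong to the sweep that stored $\beta$. Let the incomplete ones first select $\sigma_1,\sigma_2,\dots$ at the states $\alpha_1,\alpha_2,\dots$, in this order. Each $\sigma_i$ is compatible with $\alpha_i$.

Let $i<j$. The cut of $\sigma_i$ is not contained in that of $\beta$, and hence not in that of $\alpha_j$. It is not contained in the reverse of the cut of $\alpha_i$, and hence not in the reverse of the cut of $\alpha_j$. So $\alpha_j$ splits $\sigma_i$. Previously selected clusters have priority, yet a new cluster is selected at $\alpha_j$. Thus $\sigma_i$ is incompatible with $\alpha_j$, and Lemma 2.3(ii) applies again. □

### 4.3 Paying for the links

Unwinding the definition of a leg or a route within its own sweep gives a decreasing sequence of steps, which we call its *trail*. The trail of the route of a demand begins with the crossing that passes the demand. At a crossing, the trail takes one link. At an absorption, it *calls* one leg of the absorbed cluster.

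**Fact 4.3.** *In phase $\varphi$, the paid crossings on one trail cost at most $T_\varphi$.*

*Proof.* Consider a paid crossing from $X_i$ by the arc $u^+\to v^-$, and let $X_j$ be the first state containing $u^+$. The link costs $y_j+\dots+y_i$. The trail continues with the step from $X_{j-1}$, or ends if $j=0$. So different crossings on the trail are paid by disjoint sets of states. □

*Proof of Theorem 2.6.* For each sweep $S$, we define a set $Q_S$ of copies whose legs in $S$ are *requested*. The sets are defined from the last round backwards. For every cluster $\sigma$ stored by $S$, with cut $C$, the set $Q_S$ contains:

- the $\ell$ copies $v^-$ with $v\in\partial C$;
- the two special copies of each use $(S',\sigma)$;
- for each use $(S',\sigma)$, every $w$ such that $P_\sigma(w)$ is called by one of the at most two routes bought from $S'$;
- for each use $(S',\sigma)$, every $w$ such that $P_\sigma(w)$ is called by a requested leg of $S'$.

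Consider a link of a bought route or a requested leg. Either it is the link of a paid crossing on the corresponding trail, or it belongs to a requested leg from an earlier round. By induction, every link bought in a round is the link of a paid crossing on the trail of some bought route or requested leg. By Fact 4.3, the total cost is at most
$$\sum_\varphi T_\varphi\sum_{S\text{ in phase }\varphi}\big(|Q_S|+2\big).\tag{3}$$

We first count the calls made by the requested legs of a sweep $S'$. On the trail of a leg, the successor of a step depends only on that step: it is the step at which the tail of the crossed arc, or the plus copy of the root of the absorbed cluster, entered. Hence these trails form a rooted forest, in which the successor of a step is its parent. For each requested copy outside the initial state, attach a leaf to the step at which it entered.

The leg called at an absorption is determined by the child from which the trail arrives. So an absorption with $h\ge1$ children calls at most $h$ different legs. Call $h-1$ its *excess*. The excesses in a rooted forest sum to at most its number of leaves, which is at most $|Q_{S'}|$.

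A sweep absorbs a given cluster at most once. Consequently, each use contributes at most five requests, plus the excess of its absorption if there is one. The total excess of $S'$ is at most $|Q_{S'}|$.

Let the *layer* $(\varphi,i)$ consist of the sweeps of the $i$-th rounds at all centres in phase $\varphi$. Order the layers lexicographically. A sweep absorbs only clusters from earlier layers. Indeed, the cut of an absorbed cluster lies within a member of the current halo. So if the cluster comes from the same phase, it comes from an earlier round at the same centre.

Fix a layer $\Lambda$ of phase $\varphi$. Let $K$ be the number of clusters stored in phase $\varphi$ or later, and let $U$ be the number of uses of these clusters. Summing the requests over all layers from $\Lambda$ onwards gives
$$\sum_{S\text{ in layers}\,\ge\Lambda}|Q_S|\ \le\ \ell K+5U+\sum_{S'\text{ in layers}\,>\Lambda}|Q_{S'}|,$$
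and therefore $\sum_{S\in\Lambda}|Q_S|\le\ell K+5U$.

The guards of these uses are among the $K$ clusters, so Lemma 4.2 gives $U\le(\nu+1)\mu K$. In one phase, a centre has at most $\nu+1$ rounds, a round has at most $\nu$ sweeps, and a sweep stores at most $\nu$ clusters. Thus $K\le(\nu+1)\nu^2\sum_{\psi\ge\varphi}N_\psi$. Since a phase has at most $\nu+1$ layers, (3) is
$$O(\nu^5\mu)\sum_{\varphi\le\psi}T_\varphi N_\psi .$$

Finally, put $g_\varphi=N_\varphi T_\varphi$. Every phase multiplies $|Z|/T$ by at most $1-\varepsilon$. Hence, for $\varphi\le\psi$,
$$T_\varphi N_\psi=\sqrt{g_\varphi g_\psi}\,\sqrt{\frac{N_\psi/T_\psi}{N_\varphi/T_\varphi}}\ \le\ \frac{g_\varphi+g_\psi}{2}\,(1-\varepsilon)^{(\psi-\varphi)/2}.$$
Summing the geometric series gives $\sum_{\varphi\le\psi}T_\varphi N_\psi=O(\nu)\sum_\varphi g_\varphi$. □

## 5 Algorithmic aspects

To complete the proof of Theorem 1.2, we check that the algorithm runs in polynomial time.

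Form a digraph on the copies. Give each arc $v^-\to v^+$ capacity one. Give infinite capacity to each arc $v^+\to v^-$, and to the arcs $u^+\to v^-$ and $v^+\to u^-$ for every edge $uv$ of $H+F$. The open cuts separating $(s,t)$ are exactly the source sides of the $s^+$–$t^-$ cuts of capacity $\ell$, and no such cut has smaller capacity. One maximum-flow computation therefore finds the least open cut that separates a given demand and contains a given set of copies, or shows that none exists.

This subroutine provides all the cuts that we need.

- The minimal open cuts and the cuts $A_d$ are among the least open cuts of the individual demands.
- A copy belongs to $B_d$ exactly when the least open cut that contains it and separates $d$ exists and lies in the halo.
- The cut $\operatorname{cl}(U)$ is the least open cut that contains $U$ and separates $d_a$, where $a$ is least with $U\subseteq B_a$.

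The chains of Lemma 3.1 are found by bipartite matching. A sweep has at most $2|V|$ steps, because its states increase strictly. Legs and routes are stored as explicit sets. After scaling the costs to integers, all durations are multiples of $1/|V|$, so their encoding length is polynomial.

At most $|V|$ phases shrink $Z$. Every state is covered by some link and loads do not exceed costs, so a sweep has total duration at most $c(L)$. Hence no centre stalls once $T>c(L)$, and there are at most $1+\log_2(|V|\,c(L)/c_{\min})$ doubling phases. By Lemma 3.7, the total number of rounds is polynomial. When the algorithm stops, every tight cut is covered. □

## 6 Discussion

Theorem 1.1 and the lower bounds of [3] show that the approximability of node-connectivity SNDP is polynomial in $k$, but the exponents are far apart. A natural next target is $O(k^3)$, which would improve on [6] for all $n$ and $k$. Our analysis multiplies the losses from several separate applications of Lemma 2.3, so reaching that target probably requires combining them.

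For small $k$, our constants are very large. We do not know whether the case $k=3$ admits a ratio close to the ratio 2 known for $k\le2$.

The algorithm is combinatorial, and the proof gives no information about the extreme points of the LP. In particular, it does not directly yield the degree-bounded extensions that often accompany iterative rounding. It would be interesting to approximate both the cost and the degree bounds within factors that depend only on $k$.

## Appendix

### Proof of Theorem 1.1

The set-pair relaxation has a variable $0\le x_e\le1$ for each edge of $G$. For all disjoint node sets $U_0,U_1$ and all $s\in U_0$, $t\in U_1$, it requires the edges between $U_0$ and $U_1$ to have total value at least
$$r(s,t)-|V(G)-U_0-U_1|.$$
Let $x$ be an optimal solution. Its cost is at most $\mathrm{opt}(G)$.

Starting from $E_0=\emptyset$, we construct edge sets $E_0\subseteq\dots\subseteq E_k$ such that $E_\ell$ contains $\min\{\ell,r(s,t)\}$ internally disjoint $s$–$t$ paths for all $s,t$. Given $E_\ell$, obtain $H$ from $(V(G),E_\ell)$ by subdividing every edge once. The links are the edges of $G$ outside $E_\ell$, and the demands are the ordered pairs with $r(s,t)>\ell$. This is an instance of the augmentation problem.

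We claim that $x$, restricted to the links, is feasible for (LP). Let $X$ be a tight cut, and let $U_0$ and $U_1$ be the sets of original nodes in its interior and exterior. Suppose that $\partial X$ has $a$ original nodes and $\ell-a$ subdividing nodes. The edges between $U_0$ and $U_1$ have total value at least $\ell+1-a$. At most $\ell-a$ of them belong to $E_\ell$, because each such edge has its subdividing node in $\partial X$. So the links covering $X$ have total value at least one.

Let $F$ be the set returned by Theorem 1.2, and put $E_{\ell+1}=E_\ell\cup F$. Suppose that some demand $(s,t)$ has only $\ell$ internally disjoint paths in $E_{\ell+1}$. After subdividing all edges of $E_{\ell+1}$, Menger's theorem gives a set of $\ell$ nodes separating $s$ from $t$. All these nodes belong to $H$, since $H$ already has $\ell$ internally disjoint $s$–$t$ paths. Take them as the boundary of a cut, and take the nodes of $H$ in the component of $s$ as its interior. This cut is tight and is not covered by $F$, a contradiction.

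Thus $E_k$ is feasible, and its cost is at most $\sum_{\ell<k}O((\ell+1)^{24})=O(k^{25})$ times the cost of $x$. □
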